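# The Van Vleck formula holds up to time 1/h on negatively curved manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every closed Riemannian manifold of negative curvature, we prove that the Van Vleck sum over classical trajectories approximates the semiclassical Schrödinger propagator in operator norm, with error $O(h|t|)$ for $|t|\le 1/h$. This is the time scale predicted by Tomsovic and Heller, and it is sharp. With $N$ corrections along each trajectory, the analytically continued sum over geodesics locates the individual Laplace eigenvalues and reproduces the propagator for $|t|\ll h^{-N-1}$, once $N$ is large. This range goes beyond the Heisenberg time.

## 1. Introduction

### Known results

In a chaotic system, the semiclassical approximation of a wave packet at time $t$ is a sum over exponentially many trajectories. Adding their errors in absolute value restricts the approximation to $|t|\le C|\log h|$.

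- Combescure and Robert [CR] propagate coherent states up to a fraction of the Ehrenfest time. Taboada [T], the starting point of this work, reaches larger multiples of $|\log h|$ near normally hyperbolic sets.
- Bérard's parametrix [Be], Blair's Van Vleck formula [Bl] and Moy's trace formula [M] also hold for logarithmic times. Nonnenmacher and Zworski [NZ] and Faure [F] reach any multiple of $|\log h|$, for WKB states and for traces of Anosov maps respectively.
- Schubert [S] reaches $t\le \delta h^{-1/2}$ on surfaces of constant negative curvature, for Lagrangian states with horocyclic phase and analytic amplitude. He raises the extensions to time $1/h$ and to variable curvature [S, Remarks 1.10–1.11].
- In variable negative curvature, Faure and Tsujii [FT] show that the first band of zeros of the semiclassical zeta function concentrates along a line. They do not compare these zeros with individual Laplace eigenvalues.

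Tomsovic and Heller [TH] observed numerically that the approximation survives the Ehrenfest time. They argued that in smooth chaotic systems it lasts until $t\sim 1/h$; see [S, §1]. We prove this for all negatively curved manifolds and all initial states. To my knowledge, no such approximation was known beyond logarithmic times in variable curvature.

### Results

Let $M=\Gamma\backslash X$ be a closed smooth Riemannian manifold of dimension $n\ge2$ and negative sectional curvature, with universal cover $X$. Rescale so that the curvature is at most $-1$. Put $r=d(x,y)$ on $X\times X$, and let $\Theta(x,y)$ be the Jacobian of $\exp_y$ at $\exp_y^{-1}x$.

A $\Gamma$-invariant kernel $K$ acts on functions on $M$ by
$$[K]u(x)=\int_XK(x,y)u(y)\,dy.$$
Its kernel on $M$ is $\sum_\gamma K(x,\gamma y)$, with one term for each geodesic from $y$ to $x$. For $\operatorname{Re}z>0$ define
$$V_z=\big[(4\pi z)^{-n/2}\,\Theta^{-1/2}e^{-r^2/4z}\big].$$
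At $z=iht/2$ this is the Van Vleck propagator. The sum then fails to converge absolutely, so we define it as a limit from $\operatorname{Re}z>0$.

**Theorem 1.** *The family $V_z$ extends strongly continuously on $L^2(M)$ to $\operatorname{Re}z\ge0$, and*
$$\|V_z-e^{z\Delta}\|\le C|z|e^{C|z|}.$$
*In particular,*
$$\|V_{iht/2}-e^{ith\Delta/2}\|\le Ch|t|\qquad\text{for }|t|\le 1/h .$$

For a normalized coherent state $\varphi$ we have $\|\Delta\varphi\|=O(h^{-2})$. The absolutely convergent sum $V_{h^3+iht/2}\varphi$ therefore approximates $e^{ith\Delta/2}\varphi$ with error $O(h(1+|t|))$ in this range.

The rate and the time scale are sharp. On a hyperbolic 3-manifold the explicit heat kernel gives $V_z=e^ze^{z\Delta}$, so the error is exactly $|e^{iht/2}-1|$.

To go further we work at fixed energy. Let $\Omega=\{|k|>2,\ \operatorname{Im}k>-1\}$. The Euclidean outgoing Green function is
$$E_k(r)=c(k)\,r^{-\frac{n-1}2}e^{ikr}\mathfrak h(-ikr),\qquad c(k)=\tfrac12(2\pi)^{-\frac{n-1}2}(-ik)^{\frac{n-3}2}.$$
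By the standard Bessel asymptotics, $\mathfrak h(\zeta)=(2\zeta/\pi)^{1/2}e^\zeta K_{n/2-1}(\zeta)$ equals $1+O(|\zeta|^{-1})$ for $|\arg\zeta|\le5\pi/4$, away from $0$.

Derivatives act on $x$, dot products are bilinear, and $\partial_r=\nabla r\cdot\nabla$. Define the WKB coefficients by
$$b_0=-\tfrac12\log(r^{n-1}\Theta),\qquad \partial_rb_{j+1}=-\Delta b_j-\sum_{i+l=j}\nabla b_i\cdot\nabla b_l,\qquad b_{j+1}|_{r=1}=0.\tag{1.1}$$
Fix $N\ge0$ and a real smooth function $\chi(r)$, equal to $0$ for $r\le1$ and to $1$ for $r\ge2$. Set
$$b=\sum_{j=0}^N(2ik)^{-j}b_j,\qquad e_k=c(k)e^{ikr+b},\qquad G_N(k)=\big[(1-\chi)\Theta^{-1/2}E_k+\chi e_k\big].$$
This semiclassical Green function converges absolutely for large $\operatorname{Im}k$.

Let $\lambda_j^2$, with $\lambda_j\ge0$, be the distinct eigenvalues of $-\Delta$, and let $\Pi_j$ be their projectors. Put $R(k)=(-\Delta-k^2)^{-1}$ and $d_k=\min_j|k-\lambda_j|$.

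**Theorem 2.** *$G_N$ continues meromorphically to $\Omega$ as a family of bounded operators on $L^2(M)$. There are $C,\Lambda_0$ with the following properties.*

*(a) Every pole with $\operatorname{Re}k\ge\Lambda_0$ and $\operatorname{Im}k\ge-1/16$ satisfies $d_k< C|k|^{-N-1}$.*

*(b) Let $\Lambda\ge\Lambda_0$ and $C\Lambda^{-N-1}\le\epsilon\le1/16$. Let $I\subset[\Lambda,2\Lambda]$ be a closed interval whose endpoints are at distance at least $\epsilon$ from all $\lambda_j$. If $f$ is holomorphic near $D=I+i[-\epsilon,\epsilon]$, then*
$$\Big\|\frac{-1}{2\pi i}\oint_{\partial D}f(k)G_N(k)\,d(k^2)-\sum_{\lambda_j\in I}f(\lambda_j)\Pi_j\Big\|\le C\Big(\frac1\Lambda+\frac{\Lambda^{-N-1}}\epsilon\Big)\sup_D|f|.$$

By Weyl's law with remainder, a unit interval near $\Lambda$ contains $O(\Lambda^{n-1})$ of the $\lambda_j$. For $N\ge n-1$ this gives two consequences.

1. **Every large $\lambda_j$ lies within $C\lambda_j^{\,n-2-N}$ of a pole of $G_N$.** Take $f=1$ and let $\epsilon$ be a large multiple of $\Lambda^{-N-1}$. Let $I$ be the component containing $\lambda_j$ of the closed $\epsilon$-neighbourhood of the spectrum. The error in (b) is less than $1$, so the integral is nonzero.

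2. **The residues of $G_N$ give $e^{ith\Delta/2}\mathbf 1_I(\sqrt{-\Delta})$ with error $O(h+|t|h^{N+1})$ for $|t|\le ch^{-N-1}$.** Here $h=1/\Lambda$, and the endpoints of $I$ are at distance at least $ch^{n-1}$ from the spectrum. Such endpoints exist in every unit interval. Take $f=e^{-ithk^2/2}$ and $\epsilon=\min(|t|^{-1},ch^{n-1})$. For comparison, the Heisenberg time is $h^{1-n}$.

### Method

The semiclassical sum solves the equation up to a second sum over the same geodesics, with an extra bounded weight. We prove that the weighted sum is controlled in $L^2$ by the unweighted one (Proposition 9). The weight is a smooth function of a finite jet of the wave front, and the flow contracts these jets. This yields the comparison up to a high power of $h$ times a sum with a rough weight. An exact form of stationary phase then bounds rough weights by smooth ones, losing only a fixed power of $h$.

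The jet bundle combines the Gaussian beam hierarchy [R] with the Grassmannian extension used in [FT]. Smoothing along stable manifolds is the Lasota–Yorke argument, as in [GL]. Using self-adjointness to avoid exponential growth is an idea of [S], and the last step is Kato's smoothing argument [K].

## 2. Jets of wave fronts

For $x\ne y$ put $\xi=\nabla r$ and $\omega=(x,\xi)\in SX$. Use Fermi coordinates $(s,v)\in\mathbb R\times\xi^\perp$ along the geodesic through $\omega$. Let $p_{-1,d}$ and $p_{j,d}$ be the degree-$d$ Taylor terms in $v$ of $r(\cdot,y)$ and $b_j(\cdot,y)$. Thus $p_{-1,1}=0$ and $p_{-1,2}=\frac12Hv\cdot v$, with $H$ symmetric.

The *variables* are the $p_{-1,d}$ with $d\ge2$, and the $p_{j,d}$ with $d\ge1$ and $0\le j\le N$. The *level* of $p_{j,d}$ is $d+3(j+1)$.

Expand $|\nabla r|^2=1$, $\partial_rb_0=-\frac12\Delta r$ and (1.1) in powers of $v$. Since $\nabla r=\partial_s+Hv\cdot\partial_v+O(|v|^2)$, induction on the level gives
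$$\dot H=-H^2-\mathcal R,\qquad \dot p=-Hv\cdot\partial_vp+P_p\quad\text{for each other variable }p.\tag{2.1}$$
Here $\mathcal R\le-1$ is the curvature operator on $\xi^\perp$. Each $P_p$ is a polynomial in variables of lower level than $p$, with coefficients smooth on $SM$.

Indeed, the right side of the equation for $b_j$ contains at most two derivatives of $r,b_0,\dots,b_{j-1}$. Its degree-$d$ part therefore involves levels at most $d+2+3j$. Derivatives in $s$ are eliminated by the equations already obtained, which does not raise the level. The same applies to $\dot p_{j,0}$, and $p_{j,0}$ itself never appears.

Add the coordinate $\varrho=e^{-r}$, with $\dot\varrho=-\varrho$. For $m\ge3N+5$, consider the vector bundle over $SM$ whose fibre coordinates $w$ are $\varrho\in\mathbb R$ and the variables of level at most $m$. Let $Z_m$ be its open subset $\{H>1/2\}$. The equations define a vector field $Y$ on $Z_m$, whose flow $\Phi_t$ covers the geodesic flow $\varphi_t$.

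Write $\mathbf j(x,y)$ for the actual jet of a pair $(x,y)$. Then $\partial_r(F\circ\mathbf j)=(YF)\circ\mathbf j$. We use the same notation on the lift to $SX$, and regard functions on $Z_m$ as functions on $Z_{m'}$ for $m'>m$. Conditions and cutoffs in $r$ are read in terms of $\varrho$, with $\varrho\le0$ counting as $r=\infty$.

**Convention.** Estimates on $Z_m$ are uniform on compact subsets and on their lifts. Multiplicative constants may depend on the compact set, on $m$ and on the number of derivatives. The exponential rates do not.

For $x_0\in X$ and an integer $T\ge0$, let $\Sigma_T$ be the part of the lifted bundle over $\varphi_{-T}(S_{x_0}X)$. Put $\theta=e^{-1/4}$.

**Lemma 3.**

1. *$Z_m$ is forward invariant, and forward orbits of compact sets are relatively compact. The jets $\mathbf j(x,y)$ with $r\ge1/2$ lie in a compact set $K_m$.*
2. *$\|\partial_w\Phi_t\|\le Ce^{-t/3}$. Two points with the same projection to $Z_{m_0}$ have images under $\Phi_t$ at distance $O(e^{-(m_0-3N-3)t/2})$.*
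3. *There is $\kappa\ge1$, depending only on $M$, such that $|\partial_\omega^\alpha\partial_w^\beta(F\circ\Phi_t)|\le Ce^{\kappa|\alpha|t}$ for $F$ in a bounded subset of $C^\infty(Z_m)$. Likewise $|\partial^\alpha\varphi_{-t}|\le Ce^{\kappa|\alpha|t}$.*
4. *For integers $0\le j\le T$, all derivatives of positive order of $\Phi_j:\Sigma_T\to\Sigma_{T-j}$ are $O(\theta^j)$.*

*Proof.* By the Riccati equation, the least eigenvalue of $H$ increases while it lies in $[1/2,1)$, and the greatest decreases when it is large. On polynomials of degree $d$, with the symmetric tensor norm, $Hv\cdot\partial_v$ is symmetric and at least $d/2$. Induction on the level now bounds all variables. The actual jets at $r=1/2$ form a compact set with $H\ge1$, by Hessian comparison. This proves 1.

The fibre linearization of $Y$ is block triangular with bounded entries. The diagonal blocks of $\varrho$ and $H$ are at most $-1$, and that of a degree-$d$ variable is at most $-d/2$. Off-diagonal blocks cost only powers of $1+t$. Variables of level greater than $m_0$ have degree greater than $m_0-3N-3$, and the fibres are convex. This proves 2.

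For the rest we use the following observation. Let maps $f_i$ have uniformly bounded derivatives of each order, and suppose that $\|D(f_j\circ\dots\circ f_{i+1})\|\le C\theta^{j-i}$ along an orbit. Then every derivative of positive order of $f^{(j)}=f_j\circ\dots\circ f_1$ is $O(\theta^j)$ at the initial point. Indeed, by induction on $l\ge2$, the chain rule gives
$$D^lf^{(i+1)}=Df_{i+1}\,D^lf^{(i)}+O(\theta^{2i}),$$
and $\sum_i\theta^{j-i}\theta^{2i}\le C\theta^j$.

By 1, the derivatives of $d(\cdot,x_0)$ are bounded outside $B(x_0,1/2)$, so the $\Sigma_T$ are uniformly smooth. On them the base contracts at rate $e^{-j}$, by Jacobi field comparison, and the fibres at rate $e^{-j/3}$. The derivative is triangular, so the observation gives 4.

For 3, choose $\kappa$ with $\|D\varphi_t\|\le Ce^{(\kappa-1)|t|}$. Along an orbit of integer length $T$, take centred bundle charts and multiply the base coordinates at time $j$ by $e^{\kappa(T-j)}$. The time-one maps remain uniformly smooth, and the base now contracts at rate $e^{-j}$. The observation applies again. The same argument treats $\varphi_{-t}$. ∎

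Ordinary derivatives of $r$ and $b_j$ of order $d\ge1$ are smooth functions of $\omega$ and the variables of level at most $d$ and $d+3(j+1)$ respectively. Conversely, each variable is a smooth function of ordinary derivatives up to its degree. Hence differentiating $F(\mathbf j(x,y))$ in $x$ amounts to applying a first-order operator $C^\infty(Z_m)\to C^\infty(Z_{m+1})$ with smooth coefficients. We use $\nabla$, $\operatorname{div}$ and $\Delta$ on jet functions in this sense.

By (1.1),
$$(\Delta+k^2)e_k=(2ik)^{-N}q_Ne_k,\qquad q_N=\Delta b_N+\sum_{\substack{i,l\le N\\ i+l\ge N}}(2ik)^{N-i-l}\nabla b_i\cdot\nabla b_l .$$
Both $q_N$ and $\nabla b$ are smooth on $Z_{3N+5}$, uniformly in $k\in\Omega$.

For $F$ vanishing on $\{r\le1/2\}$ define the weighted sum
$$\mathcal G_k[F]=\big[(F\circ\mathbf j)\,e_k\big].$$
It depends only on $F|_{K_m}$. Choose $C_1$ such that $1+|\partial_rb|\le C_1$ for $r\ge1/2$, and such that balls of radius $T$ in $X$ have volume $O(e^{C_1T})$. Then $|e_k|\le C|k|^{n/2}e^{C_1r}$ for $r\ge 1/2$, and the sum converges absolutely for $\operatorname{Im}k>2C_1$.

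For a smooth function $f$ and a vector field $\mathsf v$ on $M$, we have $f\mathcal G_k[F]=\mathcal G_k[fF]$ and
$$\mathsf v\,\mathcal G_k[F]=\mathcal G_k[ik(\mathsf v\cdot\xi)F+\mathcal D_{\mathsf v}F],\qquad \mathcal D_{\mathsf v}F=\mathsf v\cdot(\nabla F+F\nabla b),\tag{2.2}$$
$$(\Delta+k^2)\mathcal G_k[F]=\mathcal G_k[2ik\,YF+\mathcal QF],\qquad \mathcal QF=\Delta F+2\nabla b\cdot\nabla F+(2ik)^{-N}q_NF.\tag{2.3}$$

## 3. From rough weights to smooth weights

Put $A=6C_1$ and fix integers
$$l_0\ge16A,\qquad m_0\ge8A+3N+5,\qquad J\ge(n+l_0+1)/2,\qquad m_1=m_0+2J+2.$$
For $m\ge m_1$, let $\mathcal B_m$ be the Banach space of $C^{l_0}$ functions on $Z_m$ that vanish on $\{r\le1/2\}$ and are supported in a fixed compact neighbourhood of $K_m$. It is essential that $l_0$ and $m_1$ do not depend on $m$.

Given $x_0$, put $d_0=d(\cdot,x_0)$ and $\psi_T=d_0+\frac12(d_0-T)^2$.

**Proposition 4.** *Let $g\in\mathcal B_m$, $k\in\Omega$ and $x_0\in X$. There are smooth functions $F_T,\widetilde F_T$, for $T=2,3,\dots$, on the lift of $Z_{m_1}$, supported in $\{|d_0-T|\le\frac12,\ r\ge1\}$, such that*
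$$g(\mathbf j(x_0,y))e_k(x_0,y)=\sum_T\int_Xe^{ik\psi_T(x)}(F_T+\widetilde F_T)(\mathbf j(x,y))\,e_k(x,y)\,dx+O\big(|k|^ne^{-2C_1d(x_0,y)}\|g\|\big).$$
*They are linear in $g$, holomorphic in $k$ and continuous in $x_0$. For every $l$,*
$$\|F_T\|_{C^l}\le C_l|k|^{n/2}e^{-AT}\|g\|,\qquad\|\widetilde F_T\|_{C^{l_0+1}}\le C|k|^{-1}e^{-AT}\|g\|.$$

*Proof.* Assume $\|g\|\le1$.

**Step 1: smoothing along stable manifolds.** Mollify $g$ at scale $\theta^T$, using a kernel with vanishing moments. The result $g^{(T)}$ satisfies
$$\|g-g^{(T)}\|_{C^0}\le C\theta^{l_0T},\qquad\|g^{(T)}\|_{C^l}\le C_l\theta^{-lT}.$$
Let $\iota:Z_{m_0}\to Z_m$ set the higher variables to zero, and let $\pi:Z_m\to Z_{m_0}$ be the projection. On $\Sigma_T$, at level $m_0$, put $g_T=g^{(T)}\circ\Phi_T\circ\iota$. Lemma 3(4) and (2) give
$$\|g_T\|_{C^l}\le C_l,\qquad|g_T\circ\pi-g\circ\Phi_T|\le Ce^{-4AT}.\tag{3.1}$$
Set $f_2=g_2$ and $f_T=g_T-g_{T-1}\circ\Phi_1$ for $T>2$. By (3.1), $|f_T|\le Ce^{-4AT}$. Interpolation between $C^0$ and $C^{2l}$ gives $\|f_T\|_{C^l}\le C_le^{-2AT}$.

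On $\Sigma_T$, the function $\int_0^T(\partial_rb)\circ\Phi_s\,ds$ has bounded derivatives by Lemma 3(4). Its modulus is at most $C_1T+C$, by Lemma 3(2) and comparison with an actual jet in the same fibre. Thus
$$a_T=f_T\exp\int_0^T(\partial_rb)\circ\Phi_s\,ds\qquad\text{satisfies}\qquad\|a_T\|_{C^l}\le C_le^{-AT}.$$

Fix $y$ and put $T_1=\lfloor d(x_0,y)\rfloor-3$. For $T\le T_1$, let $x_T$ be the point of the segment $[x_0,y]$ at distance $T$ from $x_0$. Then $\Phi_T\mathbf j(x_T,y)=\mathbf j(x_0,y)$. Telescoping and (3.1) give, up to the permitted error,
$$g(\mathbf j(x_0,y))e_k(x_0,y)=\sum_{2\le T\le T_1}e^{ikT}a_T(\mathbf j(x_T,y))\,e_k(x_T,y).\tag{3.2}$$

**Step 2: exact stationary phase.** Let $T\le T_1$ and work on the shell $|d_0-T|\le1/2$. Put
$$\Psi=r(\cdot,y)+\psi_T,\qquad\eta=\nabla\Psi=\xi+\nabla\psi_T,\qquad\mathsf H=\nabla^2\Psi=(H\oplus0)+\nabla^2\psi_T.$$
Both $\eta$ and $\mathsf H$ are uniformly smooth jet functions. We have $\mathsf H\ge1/2$, because
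$$\nabla^2\psi_T=(1+d_0-T)\nabla^2d_0+\nabla d_0\otimes\nabla d_0.$$
The equation $\eta=0$ forces $d_0=T$ and $\xi=-\nabla d_0$. Hence $x_T$ is the only critical point of $\Psi$ in the shell.

For $\sigma\ge0$ put $\mathsf M=\sigma\mathsf H-ik$. Its eigenvalues have modulus comparable to $\sigma+|k|$ and argument in $(-2\pi/3,2\pi/3)$. Let $\mathsf D$ be the product of their principal square roots. For $F$ supported over the shell, write
$$\langle F\rangle_\sigma=\int_XF(\mathbf j(x,y))\,e^{ik\Psi+b-\sigma|\eta|^2/2}\,dx,\qquad\operatorname{Div}=\operatorname{div}+\nabla b\,\cdot\,.$$
Since $\nabla(ik\Psi-\sigma|\eta|^2/2)=-\mathsf M\eta$, integration by parts gives $\langle V\cdot\eta\rangle_\sigma=\langle\operatorname{Div}(\mathsf M^{-1}V)\rangle_\sigma$ for vector-valued $V$. Applying this twice,
$$\langle F|\eta|^2\rangle_\sigma=\big\langle F\operatorname{tr}(\mathsf M^{-1}\mathsf H)+\operatorname{Div}\big(\mathsf M^{-1}\operatorname{Div}(F\mathsf M^{-1})\big)\big\rangle_\sigma .$$
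Also $\partial_\sigma\mathsf D=\frac12\operatorname{tr}(\mathsf M^{-1}\mathsf H)\mathsf D$. The trace terms therefore cancel, and
$$\frac d{d\sigma}\langle\mathsf DB_\sigma\rangle_\sigma=\langle\mathsf D(\partial_\sigma-P_\sigma)B_\sigma\rangle_\sigma,\qquad P_\sigma B=\frac1{2\mathsf D}\operatorname{Div}\big(\mathsf M^{-1}\operatorname{Div}(\mathsf DB\,\mathsf M^{-1})\big).\tag{3.3}$$
The operator $P_\sigma$ raises the level by two. Its coefficients are $O((\sigma+|k|)^{-2})$ with all derivatives.

Extend $(2\pi)^{-n/2}(\det\mathsf H)^{1/2}a_T$ from $\Sigma_T$ to a function $B^0$ supported over the open shell. We do this by normal projection onto $\varphi_{-T}(S_{x_0}X)$ in a tubular neighbourhood of fixed size, parallel transport in the jet bundle, and a cutoff. This is linear, continuous in $x_0$, and preserves the bounds. Define
$$B^{j+1}_\sigma=-\int_\sigma^\infty P_{\sigma'}B^j_{\sigma'}\,d\sigma',\qquad B_\sigma=\sum_{j=0}^JB^j_\sigma.$$
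Then $B^j_\sigma=O((\sigma+|k|)^{-j}e^{-AT})$ in every $C^l$, and $(\partial_\sigma-P_\sigma)B_\sigma=-P_\sigma B^J_\sigma$.

For fixed $k$ and $y$, Laplace's method gives
$$\lim_{\sigma\to\infty}\langle\mathsf DB_\sigma\rangle_\sigma=\big(a_T\,e^{ik\Psi+b}\big)\big|_{x=x_T}.$$
Multiplied by $c(k)$, this is the $T$-th term of (3.2). Integrating (3.3) over $\sigma\in[0,\infty)$ turns it into the $T$-th integral of the proposition, with
$$F_T=\chi\,(-ik)^{n/2}B_\sigma|_{\sigma=0},\qquad\widetilde F_T=-\chi\int_0^\infty\mathsf D\,(P_\sigma B^J_\sigma)\,e^{-\sigma|\eta|^2/2}\,d\sigma .$$
Here $\chi=1$ on the shell because $T\le T_1$. These formulas do not involve $y$, so they define $F_T$ and $\widetilde F_T$ for every $T$. The bound on $F_T$ is immediate, and
$$\|\widetilde F_T\|_{C^{l_0+1}}\le Ce^{-AT}\int_0^\infty(\sigma+|k|)^{\frac n2-2-J+\frac{l_0+1}2}\,d\sigma\le C|k|^{-1}e^{-AT}.$$

**Step 3: the tail.** If $T>T_1$, then $r\le2T+4$ on the shell. The $T$-th integral is thus $O(|k|^ne^{(4C_1-A)T})$. The sum over these $T$ is within the permitted error. ∎

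**Corollary 5.** *For $g\in\mathcal B_m$, the operator $\mathcal G_k[g]$ continues meromorphically to $\Omega$. Outside a discrete set independent of $g$, the map $(g,u)\mapsto\mathcal G_k[g]u$ is bounded from $\mathcal B_m\times L^2$ to $L^2$. There is a bounded set $\mathcal F\subset C^\infty(Z_{m_1})$ of functions supported in $\{r\ge1\}$ such that, for large $|k|$ outside the discrete set,*
$$S_m:=\sup_{\|g\|\le1}\|\mathcal G_k[g]u\|\le C|k|^{n/2}\sup_{F\in\mathcal F}\|\mathcal G_k[F]u\|+C|k|^n\|u\|.\tag{3.4}$$

*Proof.* Sum $e^{ik\psi_T}(F_T+\widetilde F_T)$ over $T$ and over all $\Gamma$-translates. Multiply by a fixed cutoff equal to $1$ near $K_m$, and call the result $\mathcal K_{k,x_0}g\in\mathcal B_m$. At most $Ce^{C_1T}$ translates overlap, so the series converges in $C^{l_0+1}$.

Put $\ell_k(g)=\int_M\mathcal G_k[g]u$. For large $\operatorname{Im}k$, Proposition 4 gives
$$\mathcal G_k[g]u(x_0)=\ell_k(\mathcal K_{k,x_0}g)+\nu_{k,x_0}(g),\qquad|\nu_{k,x_0}(g)|\le C|k|^n\|g\|\|u\|.\tag{3.5}$$
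The term $\nu_{k,x_0}$ is holomorphic and obeys this bound on all of $\Omega$, because the error in Proposition 4 is summable over $\Gamma$.

Integrating $x_0$ over a fundamental domain gives $\ell_k(I-\mathcal K_k)=\nu_k$. The holomorphic family $\mathcal K_k$ gains a derivative, so it is compact on $\mathcal B_m$. Since $\psi_T\ge1$ on the shells, $\|\mathcal K_{i\beta}\|\to0$ as $\beta\to+\infty$. The analytic Fredholm theorem continues $\ell_k$ to $\Omega$, and (3.5) continues $\mathcal G_k$. The identities of §2 persist by analytic continuation.

To prove (3.4), split the $T$-th shell by a uniformly smooth partition of unity $\zeta_i$ into $O(e^{C_1T})$ pieces, each of which embeds in $M$. Take $e^{ik\psi_T}$ outside $\mathcal G_k$. Then
$$|\ell_k(\mathcal K_{k,x_0}g)|\le C\sum_{T,i}e^{C_1T}\big(\|\mathcal G_k[\zeta_iF_T]u\|+\|\mathcal G_k[\zeta_i\widetilde F_T]u\|\big).$$
Let $\mathcal F$ consist of all the functions $|k|^{-n/2}e^{AT}\zeta_iF_T$ with $\|g\|\le1$. The terms with $\widetilde F_T$ sum to at most $C|k|^{-1}S_m$. As $S_m$ is finite, they can be absorbed. ∎

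## 4. The weighted sum is controlled by the unweighted sum

Put
$$\langle u\rangle_k=\|R(k+2i)u\|+|k|^{-2}\|u\|.$$
We first treat short geodesics.

**Lemma 6.** *Let $\beta(x,y)$ range over a bounded set of smooth invariant functions supported in $\{r\le3\}$. Then $\|[\beta E_k]u\|\le C\|R(k+2i)u\|$ for $k\in\Omega$.*

*Proof.* Write $u=(-\Delta-(k+2i)^2)v$ and integrate by parts in $y$. We obtain $\beta(x,x)v$, plus terms $[\beta'E_k']v$ and $k[\beta'E_k]v$ with $|\partial^\alpha\beta'|\le Cr^{-|\alpha|}$. It suffices to bound these two operators uniformly in $k$.

Schur's test handles $r\le2/|k|$. On a dyadic shell $r\sim2^{-j}\ge1/|k|$, each kernel has the form $(|k|2^j)^{(n-1)/2}a\,e^{ikr}$, with $|\partial^\alpha a|\le C2^{j|\alpha|}$. Localize to balls of radius comparable to $2^{-j}$ and rescale.

Hörmander's estimate says that an oscillatory integral operator with frequency $\lambda$, whose real phase has mixed Hessian of rank $n-1$, has norm $O((1+|\lambda|)^{-(n-1)/2})$. This is [So, Theorem 2.1.1] with one variable frozen on each side. It applies uniformly to the rescaled distance, with $\lambda=2^{-j}\operatorname{Re}k$. The factor $e^{-r\operatorname{Im}k}$, placed in the amplitude, gains any power of $(1+2^{-j}|\operatorname{Im}k|)^{-1}$. The dyadic piece thus has norm at most
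$$C(|k|2^j)^{\frac{n-1}2}\,2^{-jn}\,(|k|2^{-j})^{-\frac{n-1}2}=C2^{-j}.$$
These bounds are summable. ∎

For large $|k|$, the ratio $e_k/E_k$ is uniformly smooth on $1/2\le r\le3$. Hence
$$\|\mathcal G_k[F]u\|\le C\langle u\rangle_k\quad\text{for }F\text{ bounded in }C^\infty\text{ and supported in }\{1/2\le r\le3\}.\tag{4.1}$$

Fix $c_1\ge1$. In the rest of this section $\operatorname{Re}k$ is large, $-1/16\le\operatorname{Im}k\le c_1$, and $h=1/\operatorname{Re}k$. We exclude the discrete sets of Corollary 5 for the finitely many $m$ that occur.

Put $\delta=1/(2n+4)$. A family of functions on $Z_m$, possibly depending on $k$, is *bounded in $S^\delta_m$* if
$$|\partial_\omega^\alpha\partial_w^\beta F|\le C_{\alpha\beta}h^{-\delta|\alpha|}$$
on compact sets. Define $S^0_m$ in the same way, with $\delta$ replaced by $0$.

The symbol $W^\delta_m$ denotes $\sup_F\|\mathcal G_k[F]u\|$ over a bounded family in $S^\delta_m$ whose members vanish on $\{r\le r_1\}$, for a common $r_1>1/2$. Define $W^0_m$ likewise. An inequality written with $\lesssim$ means that, for each family on the left, there are families on the right and a constant for which it holds for all $k$ and $u$.

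The next lemma removes the dependence of a weight on $\omega$.

**Lemma 7.** *Let $\vartheta$ be a fixed smooth function of $\varrho$ that vanishes near $\{r\le1/2\}$. For $F$ in a bounded family of $S^\delta_m$, there is a bounded family $\mathcal F'$ in $S^0_m$ such that*
$$\|\mathcal G_k[\vartheta F]u\|\lesssim\sup_{B\in\mathcal F'}\|\mathcal G_k[\vartheta B]u\|+h^{1/2}W^\delta_{m+1}.$$
*If $F$ depends only on $\omega$, one can take $\mathcal F'=\{1\}$.*

*Proof.* First let $F=a(\omega)B$, with $a\in S^\delta$ and $B\in S^0_m$ supported over a compact subset of a chart of $M$. Regard $\xi$ as a covector in this chart. Extend $a$ to a compactly supported $S^\delta$ symbol on $\mathbb R^{2n}$, and write
$$a(x,\xi)=\int\hat a(x,p)e^{ip\cdot\xi}\,dp,\qquad|\hat a(x,p)|\le C_l(1+h^\delta|p|)^{-l}\quad\text{for all }l.$$
Put $v_{p,s}=\mathcal G_k[e^{isp\cdot\xi}\vartheta B]u$. By (2.2) and the identity $i(1-hk)=h\operatorname{Im}k$,
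$$\frac d{ds}\,v_{p,s}\big(x+(1-s)hp\big)=h\,\mathcal G_k[B_{p,s}]u\big(x+(1-s)hp\big),$$
where $B_{p,s}=\big((\operatorname{Im}k)\,p\cdot\xi-\mathcal D_p\big)(e^{isp\cdot\xi}\vartheta B)$. Integrate over $s\in[0,1]$, and then against $\hat a$:
$$\mathcal G_k[a\vartheta B]u=a(x,hD)\,\mathcal G_k[\vartheta B]u+h\iint\hat a(x,p)\,\mathcal G_k[B_{p,s}]u\big(x+(1-s)hp\big)\,ds\,dp.$$

Since $\delta<1/2$, the operator $a(x,hD)$ is uniformly bounded on $L^2$ by the Calderón–Vaillancourt theorem [Z, Theorem 4.23]. The functions
$$h^{2\delta}(1+h^\delta|p|)^{n+1}\sup_x|\hat a(x,p)|\;B_{p,s}\tag{4.2}$$
form a bounded family in $S^\delta_{m+1}$. The double integral term is therefore $\lesssim h^{1-(n+2)\delta}W^\delta_{m+1}=h^{1/2}W^\delta_{m+1}$. If $F$ depends only on $\omega$, use a partition of unity on $M$ and let $B$ be a cutoff in $x$.

For general $F$, cut off near $K_m$, localize in $SM$, and expand in a Fourier series in $w$. This gives $F=\sum_\nu a_\nu(\omega)B_\nu$, where $B_\nu$ is $e^{i\nu\cdot w}$ times a fixed cutoff. Derivatives in $w$ cost no power of $h$, so every $S^\delta$ seminorm of $a_\nu$ decays faster than any power of $|\nu|$. The seminorms of $B_\nu$ grow polynomially. Thus the functions $\|a_\nu(x,hD)\|B_\nu$, and the corresponding functions (4.2), remain bounded families after multiplication by any fixed power of $1+|\nu|$. We can therefore sum over $\nu$. ∎

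Propagation removes the dependence on the fibre variables.

**Lemma 8.** *With $\epsilon_0=\delta/(32\kappa)$,*
$$W^0_m\lesssim\|\mathcal G_k[\chi]u\|+\langle u\rangle_k+h^{\epsilon_0}W^\delta_{m+2}.$$

*Proof.* Let $F$ belong to the family on the left, and put $T=\frac\delta{2\kappa}\log(1/h)$. Let $\mathbf j_0$ be the section of $Z_m$ with $H=I$ and all other fibre coordinates zero. Define
$$a=F\circ\Phi_T\circ\mathbf j_0\circ\varphi_{-T},\qquad F_s=(F-a)\circ\Phi_s\quad(0\le s\le T).$$
The function $a$ depends only on $\omega$, and $a\circ\varphi_s=F\circ\Phi_T\circ\mathbf j_0\circ\varphi_{s-T}$. By Lemma 3(3), $a$ and $F_s$ are bounded in $S^\delta_m$.

The value $F_s(\omega,w)$ is the difference of the values of $F\circ\Phi_s$ at two points of one fibre, namely $(\omega,w)$ and $\Phi_{T-s}\mathbf j_0(\varphi_{s-T}\omega)$. Lemma 3(2) gives $|F_s|\le Ce^{-s/4}$. By interpolation in rescaled base coordinates, the family $e^{s/8}F_s$ is bounded in $S^\delta_m$.

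Decompose
$$F=(1-\chi)F+\chi a+\chi F_0.$$
The first term is handled by (4.1), and the second by Lemma 7. For the third, put $v_s=\mathcal G_k[\chi F_s]u$. Since $\partial_sF_s=YF_s$, equation (2.3) gives
$$\partial_sv_s+\frac{ih}2(\Delta+k^2)v_s=-\mathcal G_k[\chi'F_s]u+\mathcal G_k\Big[\Big((1-hk)Y+\frac{ih}2\mathcal Q\Big)(\chi F_s)\Big]u.$$
Apply Lemma 7 with $\vartheta=\chi'$, followed by (4.1), to the first term on the right. In the second term use $1-hk=O(h)$ and $h^{1-2\delta}\le h^{1/2}$. The norm of the right side is then
$$\lesssim e^{-s/8}\big(\langle u\rangle_k+h^{1/2}W^\delta_{m+2}\big).$$

Because $\Delta$ is self-adjoint, $\|e^{ish(\Delta+k^2)/2}\|=e^{-s\operatorname{Im}k}\le e^{s/16}$. Duhamel's formula gives
$$\|v_0\|\lesssim e^{T/16}\|v_T\|+\langle u\rangle_k+h^{1/2}W^\delta_{m+2}.$$
Finally, $\|v_T\|\lesssim e^{-T/8}W^\delta_m$ and $e^{-T/16}=h^{\epsilon_0}$. ∎

**Proposition 9.** *There are $k_0,l,C$ with the following property. Let $\operatorname{Re}k\ge k_0$ and $-1/16\le\operatorname{Im}k\le c_1$, with $k$ outside a discrete set. For every $F\in C^l(Z_{m_1})$ supported in $\{r\ge1\}$,*
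$$\|\mathcal G_k[F]u\|\le C\|F\|_{C^l}\big(\|\mathcal G_k[\chi]u\|+\langle u\rangle_k\big).$$
*The $C^l$ norm is taken on a fixed compact neighbourhood of $K_{m_1}$.*

*Proof.* Write $\mathcal N=\|\mathcal G_k[\chi]u\|+\langle u\rangle_k$. Lemma 7, with $\vartheta=1$ on the supports of the given family, and Lemma 8 yield
$$W^\delta_m\lesssim\mathcal N+h^{\epsilon_0}W^\delta_{m+2}.$$
Also $W^\delta_m\lesssim h^{-\delta l_0}S_m$, by the definition of $S_m$.

The numbers $\epsilon_0$ and $l_0$ do not depend on $m$. Choose an integer $j$ with $j\epsilon_0\ge\delta l_0+n+2$, and put $m=m_1+2j$. After $j$ iterations,
$$W^\delta_{m_1}\lesssim\mathcal N+h^{n+2}S_m.\tag{4.3}$$
Apply this to the family $\mathcal F$ in (3.4). We obtain
$$h^{n+2}S_m\le Ch^{n/2+2}\big(\mathcal N+h^{n+2}S_m\big)+Ch^2\|u\|.$$
Thus $h^{n+2}S_m\le C\mathcal N$ for $\operatorname{Re}k\ge k_0$. With this fixed $k_0$, inequality (4.3) gives $W^0_{m_1}\lesssim\mathcal N$ for every bounded family.

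Consequently $F\mapsto\sup_{k,u}\|\mathcal G_k[F]u\|/\mathcal N$ is a seminorm that is bounded on bounded sets of smooth functions supported in $\{r\ge1\}$. On a Fréchet space such a seminorm is continuous. This gives the estimate for some $l\ge l_0$, and it extends to $F\in C^l$ by density. ∎

## 5. Proof of Theorem 2

Since $\Delta r=(n-1)/r+\partial_r\log\Theta$,
$$(-\Delta-k^2)(\Theta^{-1/2}E_k)=\delta_y-E_k\,\Delta\Theta^{-1/2}.\tag{5.1}$$
Combining this with the equation for $e_k$ and continuing analytically, we get
$$G_N=R-RL_k-(2ik)^{-N}R\,\mathcal G_k[\chi q_N].\tag{5.2}$$
Here $L_k$ is holomorphic on $\Omega$, with kernel
$$(1-\chi)E_k\,\Delta\Theta^{-1/2}+(\Delta\chi+2\nabla\chi\cdot\nabla)(e_k-\Theta^{-1/2}E_k).$$
On $1\le r\le2$ we have $e_k/(\Theta^{-1/2}E_k)=1+O(|k|^{-1})$ in $C^\infty$. Lemma 6 therefore gives, for large $|k|$,
$$\|L_ku\|\le C\langle u\rangle_k,\qquad\|\mathcal G_k[\chi]u\|\le\|G_Nu\|+C\langle u\rangle_k.$$

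In the region of Proposition 9, equation (5.2) now implies
$$\|G_Nu\|\le\|Ru\|+\|RL_ku\|+C|k|^{-N}\|R\|\big(\|G_Nu\|+\langle u\rangle_k\big).$$
If $|k|^{-N}\|R(k)\|$ is less than a small constant $c_0$, we can absorb $\|G_Nu\|$. The spectral theorem gives $\|R(k+2i)u\|\le\|R(k)u\|$. Applying Proposition 9 again,
$$\|\mathcal G_k[F]u\|\le C\|F\|_{C^l}\big(\|Ru\|+\|RL_ku\|+|k|^{-2}\|u\|\big).\tag{5.3}$$
This bound is locally uniform, so the excluded discrete points in this region are not poles.

We have $\|R(k)\|\le1/(d_k\operatorname{Re}k)$. The smallness condition therefore holds when $d_k\ge C|k|^{-N-1}$. Taking $c_1>2C_1$, above which the sum converges absolutely, proves (a).

For (b), normalize $\sup_D|f|=1$ and insert (5.2) in the contour integral. The term $R$ gives $\sum_{\lambda_j\in I}f(\lambda_j)\Pi_j$.

Let $D'$ be the $\frac12$-neighbourhood of $D$. Subharmonicity and the spectral theorem give
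$$\sum_j\sup_{k\in D}\|\Pi_jL_ku\|^2\le C\int_{D'}\|L_ku\|^2\,d\mathrm{Area}(k)\le C\Lambda^{-2}\|u\|^2.\tag{5.4}$$
The term $RL_k$ contributes $\sum_{\lambda_j\in I}f(\lambda_j)\Pi_jL_{\lambda_j}$. By (5.4) its norm is $O(\Lambda^{-1})$.

For the last term, note that for every $j$,
$$\int_{\partial D}|\lambda_j^2-k^2|^{-2}\,|d(k^2)|\le\frac C{\Lambda\epsilon}.$$
Together with (5.3) and (5.4), this shows for unit vectors $u,v$ that
$$\int_{\partial D}\big(\|R(k)^*v\|^2+\|\mathcal G_k[\chi q_N]u\|^2\big)\,|d(k^2)|\le\frac C{\Lambda\epsilon}.$$
By Cauchy–Schwarz, the last term of (5.2) contributes $O(\Lambda^{-N-1}/\epsilon)$. ∎

## 6. Proof of Theorem 1

Take $N=0$. For a large constant $\mu_0$, put
$$\mathcal U=\{k:\operatorname{Im}k>0,\ \operatorname{dist}(k^2,[0,\infty))>\mu_0\},\qquad\{u\}_k=\|R(k)u\|+|k|^{-2}\|u\|.$$

**Step 1: a bound on all of $\mathcal U$.** We claim that for some $l$, and all $F\in C^l(Z_{m_1})$ supported in $\{r\ge1\}$, the operator $\mathcal G_k[F]$ is holomorphic on $\mathcal U$ and
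$$\|\mathcal G_k[F]u\|\le C\|F\|_{C^l}\{u\}_k.\tag{6.1}$$
By complex conjugation we may assume $\operatorname{Re}k\ge0$. On any strip $\operatorname{Im}k\le c_1$, the claim follows from (5.3) once $\mu_0$ is large. In particular it holds, with some order $l_1$, on a half-line $[k_1,\infty)+i$.

It remains to treat $\operatorname{Im}k\ge l_1+2$. Put $k'=\max(\operatorname{Re}k,k_1)+i$ and $\varrho_+=\max(\varrho,0)$. Since $b=b_0$ does not depend on $k$,
$$\mathcal G_k[F]=\frac{c(k)}{c(k')}\,\mathcal G_{k'}\big[F\varrho_+^{-i(k-k')}\big].$$
For fixed $k-k'$, this identity holds where the sums converge, and hence by continuation. On $\varrho\le e^{-1}$ the extra factor has $C^{l_1}$ norm $O((\operatorname{Im}k)^{l_1}e^{-\operatorname{Im}k})$. The ratios $|c(k)/c(k')|$ and $\{u\}_{k'}/\{u\}_k$ grow at most polynomially in $\operatorname{Im}k$. This proves (6.1).

**Step 2: the error operator.** For large $\operatorname{Im}k$ let $Q(k)=[E_k\,\Delta\Theta^{-1/2}]$. We claim that $Q$ extends holomorphically to $\mathcal U$, with
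$$\|Q(k)u\|\le C\{u\}_k.\tag{6.2}$$
Lemma 6 handles the part of the kernel multiplied by $1-\chi$. Since $\Theta^{-1/2}=r^{(n-1)/2}e^{b_0}$, the remaining kernel is
$$\chi\,\Big(q_0+\frac{(n-1)(n-3)}{4r^2}\Big)\,\mathfrak h(-ikr)\,e_k.$$
This is $\chi q_0e_k$, which is covered by (6.1), plus two terms $\chi Ff(r)e_k$ with $F\in\{1,q_0\}$. Each $f$ is holomorphic in $k$ and in $r$ on the sector $|\arg(r-\frac12)|\le3\pi/4$. It is $O(|r|^{-1})$ there, uniformly in $k$.

Cauchy's formula on the boundary $\mathcal C$ of this sector, oriented upwards, gives for $r\ge1$
$$f(r)=\int_0^\infty e^{-sr}\check f(s)\,ds,\qquad\check f(s)=\frac1{2\pi i}\int_{\mathcal C}e^{s\zeta}f(\zeta)\,d\zeta=O\big(e^{s/2}(1+|\log s|)\big).$$
Therefore
$$[\chi Ff e_k]=\int_0^{l+1}\check f(s)\frac{c(k)}{c(k+is)}\,\mathcal G_{k+is}[\chi F]\,ds+\mathcal G_k\Big[\chi F\int_{l+1}^\infty\check f(s)\varrho_+^s\,ds\Big].$$
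The last weight is bounded in $C^l$. For $s\ge0$ we have $k+is\in\mathcal U$ and $\{u\}_{k+is}\le\{u\}_k$. Thus (6.1) gives (6.2).

**Step 3: the contour integral.** For $\operatorname{Re}z>0$ and $\beta>0$, the Euclidean heat kernel is
$$(4\pi z)^{-n/2}e^{-r^2/4z}=\frac1{2\pi i}\int_{\operatorname{Im}k=\beta}e^{-zk^2}E_k(r)\,d(k^2).$$
Take $\beta$ large, so that all sums converge absolutely. By (5.1), $[\Theta^{-1/2}E_k]=R-RQ$. Fubini's theorem gives
$$V_z-e^{z\Delta}=-\frac1{2\pi i}\int e^{-zk^2}R(k)Q(k)\,d(k^2).\tag{6.3}$$

By (6.2), $RQ$ is bounded and holomorphic on $\mathcal U$. For any $\mu>\mu_0$ we may therefore move the contour to
$$\mathcal C_\mu=\{k:\operatorname{Im}k>0,\ \operatorname{dist}(k^2,[0,\infty))=\mu\}.$$
On this contour $|e^{-zk^2}|\le e^{\mu|z|}$ whenever $\operatorname{Re}z\ge0$. Moreover, for every $\lambda\ge0$,
$$\int_{\mathcal C_\mu}|\lambda^2-k^2|^{-2}\,|d(k^2)|\le C/\mu.$$
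The spectral theorem and (6.2) now give
$$\int_{\mathcal C_\mu}\|R(k)^*v\|^2\,|d(k^2)|\le\frac C\mu\|v\|^2,\qquad\int_{\mathcal C_\mu}\|Q(k)u\|^2\,|d(k^2)|\le\frac C\mu\|u\|^2.$$
By Cauchy–Schwarz in (6.3),
$$\|V_z-e^{z\Delta}\|\le Ce^{\mu|z|}/\mu.$$
The choice $\mu=\mu_0+1/|z|$ gives the stated bound.

Finally, fix $\mu$ and $u$. The same Cauchy–Schwarz estimate shows that the tails of (6.3), applied to $u$, tend to zero uniformly for bounded $z$ with $\operatorname{Re}z\ge0$. This gives the strongly continuous extension to the closed half-plane, and the bound passes to the limit. ∎
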